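\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pdet}{\operatorname{det}'}
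\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Transition times of chaotically driven maps]
{Transition times of chaotically driven maps:\\ an Eyring--Kramers law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperbolic map that drives a variable $y\in\R^d$ in steps of size $\eps$ can push it, at rare
moments, from one attractor of the averaged equation to another. The waiting time for such a
transition has been known on the logarithmic scale. We find its exact asymptotics. Suppose that the
cheapest escape route is unique and nondegenerate, which for $d=1$ only means that escape is
possible. Then the waiting time is asymptotically exponential with mean
$(1+o(1))\frac{2\pi}{\eps K}e^{\Delta/\eps}$, where $\Delta$ and $K$ are expressed through the
leading eigendata of a family of transfer operators. We assume neither a gradient structure nor
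smoothness of the quasi-potential at the saddle. For the sigmoidal maps of Keller and Otani we obtain
both transition rates, and the size of the set over which the invariant graphs stay at their lower
level.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about skew products
\begin{equation}\label{eq:skew}
f(\theta,y)=(T\theta,f_\theta(y)),\qquad
f_\theta(y)=y+\eps\,\omega(\theta,y)+O(\eps^2),\qquad y\in\R^d,
\end{equation}
in which a hyperbolic map $T$ drives a slow variable. For about $1/\eps$ steps, $y$ follows an
averaged differential equation. If that equation has several attractors, then on much longer time
scales an untypical stretch of the driving orbit may carry $y$ from one of them to another.

Keller and Otani \cite{KO} classified the invariant graphs of sigmoidal maps driven by a baker
transformation. Their main example is $\arctan(ry)$ plus a multiple of $\cos2\pi x$, with $r$ close
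to $1$. After rescaling it has the form \eqref{eq:skew}. For weak forcing it has two separate
attracting graphs. For stronger forcing these graphs agree almost everywhere, so the response is
synchronized. Nevertheless trajectories stay near one of two levels for a very long time: one
simulation in \cite{KO} shows a single switch in $10^7$ steps. A classification of graphs cannot say
how long one has to wait for a switch, or how the time is shared between the two levels. We answer
both questions for small $\eps$, and the first one in every dimension.

\subsection{The contribution of this paper}
Let $\tau$ be the time at which $y$ leaves the basin of a sink by passing over a saddle.
Theorems~\ref{theo:main} and~\ref{theo:anosov} state that
\[
\E\tau=(1+o(1))\,\frac{2\pi}{\eps K}\,e^{\Delta/\eps},
\qquad \PP(\tau>t\,\E\tau)\to e^{-t},
\]
with formulas for $\Delta$ and $K$. The driver may be a baker map or a mixing Anosov diffeomorphism
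with any Gibbs measure. The only randomness lies in the initial condition.
Theorem~\ref{theo:sigmoid} evaluates the formulas for sigmoidal maps.

There are two obstacles. The system has no smoothing, no known invariant density and no Dirichlet
form, so the usual potential theory is not available. Moreover, for $d\geqslant2$ the
quasi-potential need not be smooth at the saddle. We work instead with two objects that are always
smooth: the unstable manifold of the sink and the stable manifold of the saddle for an associated
Hamiltonian flow. The first describes how often $y$ visits a given place near the sink. The second
describes the chance of escaping from there. The constant $K$ is a conserved current formed from
both. The distribution of $y$ is needed only on the scale $\sqrt\eps$, where real exponential moments
determine it. For this reason no non-lattice condition and no oscillatory estimate is required.

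\subsection{Relations to averaging and large deviations}
The closest earlier work is that of Kifer \cite{Kifer92,Kifer09}. He proved large deviation
principles for averaging over hyperbolic systems and identified the limit of $\eps\log\tau$, also
when $y$ acts back on the driver. For an expanding circle map coupled to one slow variable, De Simoi
and Liverani \cite{DL16,DL18} proved finer limit theorems and exponential mixing, with a rate that is
bounded below by $e^{-C/\eps}$ in the metastable case. These results leave a factor $e^{o(1/\eps)}$
in the waiting time undetermined. To our knowledge this factor has not been found before for chaotic
driving, even when $d=1$. Our Lemmas~\ref{lem:ld} and~\ref{lem:rough} are versions of the upper
bounds of Freidlin, Wentzell \cite{FW} and Kifer.

\subsection{Relations to the Eyring--Kramers law for random systems}
For reversible diffusions the law was proved by Bovier, Eckhoff, Gayrard and Klein \cite{BEGK}. The
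rigorous extensions to irreversible dynamics that we know of, such as \cite{LMS,LS,BLM}, rely on an
explicit invariant measure or on a quasi-potential that is smooth around the saddle. For general
irreversible diffusions there are formal WKB computations by Maier and Stein \cite{MS} and by Bouchet
and Reygner \cite{BR}, and for processes with Markov switching by Newby and Keener \cite{NK}. Random
walks with small, position dependent steps are a special case of our model, and for them
Theorem~\ref{theo:main} proves a formula of this general type. The error function ansatz in
Lemma~\ref{lem:committor} goes back to Matkowsky and Schuss \cite{MatSch}. Taking its phase from a
stable manifold is also a step in the quasimode construction of \cite{BLM}.

\subsection{Relations to crises and tipping}
Chaotic forcing is bounded, so it causes transitions only inside a window of parameters. This was
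stressed by Ashwin, Newman and R\"omer \cite{ANR}. Our results describe the interior of that window.
Towards its edge, the exponent in our example diverges in the way that Grebogi, Ott and Yorke
\cite{GOY} predicted for superpersistent transients, see Remark~\ref{rem:goy}.

\section{Slow maps driven by a hyperbolic base: Model and results}\label{sec:results}

\subsection{Preliminaries}

Let $X$ be a topologically mixing one-sided subshift of finite type with shift $\sigma$. We read a
point of $X$ as the past of the driving signal, with the most recent symbol first. The possible
successors of $x$ are then the points of $\sigma^{-1}x$. Let $\cB$ be the Banach space of real
H\"older functions on $X$ with some fixed exponent. Smooth means $C^\infty$.

\begin{hypothesis}\label{hyp:chain}
The process $z_n=(x_n,y_n)$ is a Markov chain on $X\times\R^d$. It jumps from $(x,y)$ to
$(x',y+\eps\omega_\eps(x',y))$, where $x'\in\sigma^{-1}x$, with probability $e^{g_\eps(x',y)}$.
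Locally uniformly,
\[
g_\eps=g+\eps g_1+O(\eps^2),\qquad \omega_\eps=\omega+\eps\omega_1+O(\eps^2),
\]
where $g$, $g_1$ and the components of $\omega$, $\omega_1$ are smooth maps from $\R^d$ to $\cB$.
\end{hypothesis}

\begin{example}\label{ex:baker}
Let $T(\xi,x)=(2\xi \bmod 1,(x+\lfloor2\xi\rfloor)/2)$ be the baker map. Let $f_\theta$ depend on
$\theta=(\xi,x)$ only through $x$, as in \cite{KO}. If $\xi$ is uniformly distributed and $x$ is
identified with its binary expansion, then $(x_n,y_n)$ is such a chain with $g_\eps=-\log2$. One may
also let the point at which the $\xi$-interval is cut depend on $(x,y)$. This gives deterministic
systems in which $y$ acts back on the driver.
\end{example}

For $y,p\in\R^d$ define an operator on $\cB$ by
\[
L_{y,p}u(x)=\sum_{x'\in\sigma^{-1}x}e^{g(x',y)+\ip{p}{\omega(x',y)}}u(x').
\]
By the Ruelle--Perron--Frobenius theorem \cite{PPol} it has a simple leading eigenvalue $e^{H(y,p)}$,
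and the rest of its spectrum lies in a smaller disc. There are an eigenfunction $h=h_{y,p}>0$ and an
eigenmeasure $\ell=\ell_{y,p}$ with $\ell(1)=\ell(h)=1$. All these objects are smooth in $(y,p)$, and
$H$ is convex in $p$. We have $H(y,0)=0$ and $h_{y,0}=1$. The \emph{averaged equation} is
\[
\dot y=\bar\omega(y):=H_p(y,0).
\]
The matrix $H_{pp}(y,p)$ is positive definite unless a nontrivial linear combination of the
components of $\omega(\cdot,y)$ is cohomologous to a constant. We write $Q(y)=H_{pp}(y,0)$, and
$H_{py}$ for the Jacobian matrix of $y\mapsto H_p$. Besides $H$, one more function enters the result:
\begin{equation}\label{eq:c}
c(y,p)=\ell\Big(\big(g_1+\ip{p}{\omega_1}\big)h+\ip{\omega}{\partial_yh}
-\ip{H_y}{\partial_ph}\Big)-\tfrac12\ip{H_p}{H_y}.
\end{equation}
Since the jump probabilities add up to one, $\ell_{y,0}(g_1)=0$, and hence $c(y,0)=0$.

\begin{hypothesis}\label{hyp:flow}
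$\Omega\subset\R^d$ is bounded and open, and $H_{pp}>0$ for $y\in\overline\Omega$. The averaged
equation has a linearly stable equilibrium $a\in\Omega$ and a hyperbolic equilibrium
$s\in\partial\Omega$ with exactly one unstable eigenvalue $\lambda>0$. Moreover:
\begin{enumerate}[a)]
\item Orbits that start in $\Omega$ tend to $a$. Orbits that start in $\partial\Omega$ tend to $a$
or to $s$.
\item Near $s$, the set $\Omega$ is one side of the local stable manifold of $s$.
\end{enumerate}
\end{hypothesis}

Thus $\Omega$ is a bounded part of the basin of $a$. Put $\cL(y,v)=\sup_p(\ip pv-H(y,p))\geqslant0$.
The \emph{action} of a Lipschitz path $\phi$ is $\cI(\phi)=\int\cL(\phi,\dot\phi)\,dt$. Let $m(y,y')$
be the infimum of the actions of all paths from $y$ to $y'$, of any duration. The
\emph{quasi-potential} and the \emph{barrier} are
\[
V=m(a,\cdot),\qquad \Delta=V(s).
\]
The points $(a,0)$ and $(s,0)$ are hyperbolic equilibria of the Hamiltonian system
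\begin{equation}\label{eq:ham}
\dot y=H_p,\qquad \dot p=-H_y .
\end{equation}
The last hypothesis says that the cheapest way out of $\Omega$ is unique and nondegenerate.

\begin{hypothesis}\label{hyp:instanton}\quad
\begin{enumerate}[a)]
\item $V>\Delta$ on $\partial\Omega\setminus\{s\}$.
\item There is a heteroclinic solution $(\gamma,\varpi)$ of \eqref{eq:ham} from $(a,0)$ to $(s,0)$
with $\cI(\gamma)=\Delta$. With $\Gamma=\gamma(\R)\cup\{a,s\}$, we have $V+m(\cdot,s)>\Delta$ on
$\overline\Omega\setminus\Gamma$.
\item Every bounded solution of the linearization of \eqref{eq:ham} along $(\gamma,\varpi)$ is a
multiple of $(\dot\gamma,\dot\varpi)$.
\end{enumerate}
\end{hypothesis}

Let $\cW^u$ be the unstable manifold of $(a,0)$ and $\cW^s$ the stable manifold of $(s,0)$. The next
lemma uses only classical calculus of variations. It is proved in the appendix.

\begin{lemma}\label{lem:geometry}
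Assume Hypotheses~\ref{hyp:chain}--\ref{hyp:instanton}.
\begin{enumerate}[(i)]
\item $V>0$ off $a$. Near $a$, the function $V$ is smooth and the local unstable manifold is the
graph of $\nabla V$. With $J=D\bar\omega(a)$,
\[
D^2V(a)^{-1}=\int_0^\infty e^{tJ}Q(a)e^{tJ^\top}dt .
\]
\item $\gamma$ is an embedded curve in $\Omega\setminus\{a\}$. Along $(\gamma,\varpi)$ the tangent
spaces of $\cW^u$ and $\cW^s$ are the graphs of symmetric matrices $W_a(t)$ and $W_s(t)$. The matrix
$W_a-W_s$ is positive semidefinite with kernel $\R\dot\gamma$.
\item There are an open set $\cN\supset\Gamma\setminus\{a\}$ and a smooth function $\zeta$ on $\cN$,
with $0$ as a regular value, such that $U:=\zeta^2/2$ has the following properties.
The graph of $-\nabla U$ lies in $\cW^s$ and contains $(\gamma,\varpi)$, and
$m(\cdot,s)\leqslant U$. The set $\cN$ is forward invariant for $\dot y=H_p(y,-\nabla U)$, and is
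attracted to the linearly stable equilibrium $s$ of this equation. We have $\zeta<0$ on
$\cN\cap\Omega$, and $\zeta>0$ near $s$ outside $\overline\Omega$. Finally
$\ip{\nabla\zeta}{Q\nabla\zeta}=2\lambda$ at $s$.
\end{enumerate}
\end{lemma}

\subsection{The transition law}

Write $\pdet$ for the product of the nonzero eigenvalues of a symmetric matrix. The empty product is
$1$. Evaluating $c$ and the derivatives of $H$ along $(\gamma,\varpi)$, we define
\begin{align}
\beta(t)&=\sqrt{\det D^2V(a)}\;
\exp\int_{-\infty}^t\Big(c-\tr\big(H_{py}+\tfrac12H_{pp}W_a\big)\Big),\label{eq:beta}\\
K&=\lim_{t\to\infty}
\frac{\beta(t)\,|\dot\gamma(t)|}
{\sqrt{2\big(\Delta-V(\gamma(t))\big)\,\pdet\big(W_a(t)-W_s(t)\big)}}\,.\label{eq:K}
\end{align}
The integral converges, because its integrand vanishes at $(a,0)$. We show below that the limit
exists in $(0,\infty)$. A transition is complete when $y$ has passed the saddle by a small fixed
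distance $\rho$. So we put
\[
D=\Omega\cup B(s,\rho),\qquad \tau=\min\{n:y_n\notin D\},\qquad
k_\eps=\frac{\eps K}{2\pi}\,e^{-\Delta/\eps}.
\]
Fix any compact set $\Omega_0\subset\Omega$ of points whose averaged orbits stay in $\Omega$.

\begin{theorem}[Eyring--Kramers law]\label{theo:main}
Assume Hypotheses~\ref{hyp:chain}--\ref{hyp:instanton}, and let $\rho>0$ be sufficiently small. As
$\eps\to0$,
\[
k_\eps\,\E_z\tau\to1\qquad\text{and}\qquad \PP_z(k_\eps\tau>t)\to e^{-t}\quad(t>0),
\]
uniformly in the initial state $z\in X\times\Omega_0$.
\end{theorem}

\begin{corollary*}
Let $d=1$ and $\Omega=(a',s)$, and assume Hypotheses~\ref{hyp:chain} and~\ref{hyp:flow} and
$V(a')>\Delta$. Suppose that for each $y\in[a,s]$ the function $\omega(\cdot,y)$ has positive mean for
some $\sigma$-invariant probability measure. For $a<y<s$ let $p(y)$ be the positive zero of
$H(y,\cdot)$. Then Hypothesis~\ref{hyp:instanton} holds, $\Delta=\int_a^sp(y)\,dy$, and
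\begin{equation}\label{eq:K1}
K=\sqrt{|\bar\omega'(a)|\,\bar\omega'(s)\,\frac{Q(s)}{Q(a)}}\;
\exp\int_a^s\frac{c-H_{py}-\frac12H_{pp}\,p'}{H_p}\,dy ,
\end{equation}
where the integrand is evaluated at $(y,p(y))$.
\end{corollary*}

The restriction to fibre maps that depend only on the past can be removed.

\begin{theorem}[General hyperbolic driving]\label{theo:anosov}
Let $T:\Theta\to\Theta$ be a mixing two-sided subshift of finite type, or a mixing basic set of an
Axiom~A diffeomorphism. Let $\nu$ be the Gibbs measure of a H\"older potential $\psi$ of pressure
zero. Let $f_\theta(y)=y+\eps\tilde\omega(\theta,y,\eps)$, where
$(y,\eps)\mapsto\tilde\omega(\cdot,y,\eps)$ is a smooth map into the H\"older functions that is
bounded together with each of its derivatives. Suppose that the pressure
$H(y,p)=P\big(\psi+\ip p{\tilde\omega(\cdot,y,0)}\big)$ satisfies Hypotheses~\ref{hyp:flow}
and~\ref{hyp:instanton}. Let $(\theta,y_0)$ have the law $\nu\times\varrho\,dy$, where $\varrho$ is a
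bounded density supported in $\Omega_0$.

Then $k_\eps\E\tau\to1$ and $\PP(k_\eps\tau>t)\to e^{-t}$ for small $\rho$. Here $K$ is given by
\eqref{eq:K}, with $c$ computed for the one-sided system constructed in the proof.
\end{theorem}

\noindent\textbf{Example~\ref{ex:baker}} (continued).
Consider the maps of \cite{KO} in the parametrization
\begin{equation}\label{eq:sigmoid}
f_x(y)=\arctan\big((1+\eps)y\big)+\alpha\,\eps^{3/2}\cos2\pi x .
\end{equation}
The simulations in \cite{KO} have $\eps=0.1$. If $y$ is measured in units of $\sqrt\eps$, then
Hypothesis~\ref{hyp:chain} holds with
\[
\omega(x',y)=F(y)+\alpha\cos(2\pi\sigma x'),\qquad F(y)=y-\tfrac13y^3,\qquad
\omega_1=\tfrac15y^5-y^3 .
\]
The averaged equation $\dot y=F(y)$ has sinks at $\pm\sqrt3$ and a saddle at $0$. Let $\tau_+$ be the
time needed to get from $-\sqrt3$ to $[\rho,\infty)$, and $\tau_-$ the time needed to get from
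$\sqrt3$ to $(-\infty,-\rho]$. Put
\[
\Lambda(u)=\lim_{n\to\infty}\frac1n\log\int_0^1\exp\Big(u\sum_{j<n}\cos(2\pi2^jx)\Big)dx .
\]
For $0<y<\sqrt3$ let $p_\pm(y)$ be the positive solution of $\Lambda(\pm\alpha p)=pF(y)$, and set
\[
\Delta_\pm=\int_0^{\sqrt3}p_\pm\,dy,\qquad
K_\pm=\sqrt2\,\exp\int_0^{\sqrt3}
\frac{p_\pm\,(y^3-y^5/5)}{\pm\alpha\Lambda'(\pm\alpha p_\pm)-F(y)}\,dy .
\]

\begin{theorem}[Sigmoidal maps]\label{theo:sigmoid}
Let $\rho>0$ be small and $\eps\to0$.
\begin{enumerate}[a)]
\item If $\alpha>2/3$, then $\tau_+$ obeys the law of Theorem~\ref{theo:main} with $\Delta_+$ and
$K_+$. If $\alpha>4/3$, then $\tau_-$ obeys it with $\Delta_-$ and $K_-$.
\item If $\alpha>4/3$, then $\Delta_+<\Delta_-$. If $\varphi$ is either of the two graphs that bound
the global attractor of \eqref{eq:sigmoid}, then
\[
\operatorname{Leb}\{\theta:\varphi(\theta)\leqslant-\rho\sqrt\eps\}
=(1+o(1))\,\frac{K_-}{K_+}\,e^{-(\Delta_--\Delta_+)/\eps}.
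\]
\end{enumerate}
\end{theorem}

So the synchronized response spends all but an exponentially small fraction of the time at the upper
level, although both the averaged equation and the distribution of $\cos2\pi x$ are symmetric.

\begin{remark}(The edge of the window)\label{rem:goy}
The only invariant measure that maximizes the mean of $\cos2\pi x$ is the point mass at $0$, so
$\Lambda(u)=u-\log2+o(1)$ as $u\to\infty$. Hence $p_+\leqslant\log2/(\alpha-F)$, and the two sides are
asymptotically equal where $\alpha-F$ is small. As $F(y)=\frac23-(y-1)^2+O(|y-1|^3)$, we get
\[
\Delta_+\sim\pi\log2\,\big(\alpha-\tfrac23\big)^{-1/2}\qquad\text{as }\alpha\downarrow\tfrac23 .
\]
This is the scaling of \cite{GOY}, here in the iterated limit in which $\eps\to0$ comes first.
\end{remark}

\begin{remark}(Scope)
For $d\geqslant2$, Hypothesis~\ref{hyp:instanton} is an assumption, and we do not prove that it is
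generic. Feedback of $y$ on the driver is allowed through the weights $g_\eps$. We do not carry out
the reduction of the smooth fully coupled systems of \cite{Kifer09,DL16} to
Hypothesis~\ref{hyp:chain}.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

Let $\cP$ be the transition operator of the chain. All estimates are for small $\eps$, and are uniform
in the initial state $z\in X\times D$. We begin with the action of $\cP$ on rapidly varying
exponentials.

\begin{lemma}\label{lem:wkb}
Let $S$ be a smooth solution of $H(y,\nabla S)=0$ on an open set. Evaluate $L$, $h$, $\ell$, $c$ and
the derivatives of $H$ at $(y,\nabla S(y))$, and put
\[
\kappa=\tfrac12\tr(H_{pp}D^2S)+c,\qquad \cT A=\ip{H_p}{\nabla A}+\kappa A .
\]
There is a linear first order operator $\cM$ such that $\ell(\cM(Ah))=\cT A$ for smooth scalar
functions $A$, and such that for smooth $\cB$-valued $u_0,u_1$, locally uniformly,
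\begin{equation}\label{eq:wkb1}
(\cP-1)\big(e^{S/\eps}(u_0+\eps u_1)\big)
=e^{S/\eps}\Big((L-1)u_0+\eps\big(\cM u_0+(L-1)u_1\big)+O(\eps^2)\Big).
\end{equation}
For each $A$ there is a $u_1$ with
\begin{equation}\label{eq:wkb2}
(\cP-1)\big(e^{S/\eps}(Ah+\eps u_1)\big)=\eps\,e^{S/\eps}\big(h\,\cT A+O(\eps)\big).
\end{equation}
The size of $u_1$ and the error in \eqref{eq:wkb2} are controlled by finitely many derivatives of
$\nabla S$ and $A$.
\end{lemma}

\begin{proof}
Taylor's formula gives \eqref{eq:wkb1} with
\[
\cM u=L\Big[\big(g_1+\ip{\nabla S}{\omega_1}+\tfrac12\ip{\omega}{D^2S\,\omega}\big)u
+\ip{\omega}{\nabla_yu}\Big].
\]
Differentiating $Lh=e^Hh$ in $p$ gives, at points where $H=0$,
\begin{equation}\label{eq:dh}
L(\omega h)+(L-1)\partial_ph=H_p\,h .
\end{equation}
In particular $\ell(\omega h)=H_p$. Differentiate twice instead, contract with $\frac12D^2S$, and
apply $\ell$. This gives
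\[
\ell\Big(\tfrac12\ip\omega{D^2S\,\omega}h+\ip\omega{D^2S\,\partial_ph}\Big)
=\tfrac12\tr(H_{pp}D^2S)+\ip{D^2S\,H_p}{\tfrac12H_p+\ell(\partial_ph)} .
\]
Now $\nabla_y(h_{y,\nabla S})=\partial_yh+D^2S\,\partial_ph$. Also $D^2S\,H_p=-H_y$, because
$H(y,\nabla S)=0$. Since $\ell\circ L=\ell$, comparison with \eqref{eq:c} yields
$\ell(\cM(Ah))=\cT A$. Finally, $L-1$ is invertible on $\ker\ell$, and the inverse depends smoothly
on $(y,p)$. So we can solve $(L-1)u_1=h\,\cT A-\cM(Ah)$.
\end{proof}

Unless stated otherwise, we use Lemma~\ref{lem:wkb} with $S=-U$ on $\cN$. Then $\kappa(s)=-\lambda$
by Lemma~\ref{lem:geometry}(iii). We take $\rho$ so small that the closed ball of radius $2\rho$
around $s$ lies in $\cN$, that $\kappa<-2\lambda/3$ on it, and that the local statements about $s$ in
Hypothesis~\ref{hyp:flow} and Lemma~\ref{lem:geometry} hold on it. We also require that every
averaged orbit which stays in this ball tends to $s$.

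The next lemma constructs a substitute for the probability of passing the saddle. Let $\Phi$ be the
standard normal distribution function, and put $e_\eps=\sqrt{\eps/2\pi}\;e^{-U/\eps}$.

\begin{lemma}\label{lem:committor}
For each $\eta\in\R$ there are functions $q_\eta$ on $X\times\cN$, depending on $\eps$, such that,
locally uniformly,
\begin{enumerate}[a)]
\item $q_\eta=\Phi(\zeta/\sqrt\eps)+O(e_\eps)$;
\item $(\cP-1)q_\eta=\eps\,e_\eps\,(-\eta h+O(\eps))$;
\item $q_\eta=e_\eps(b_\eta h+O(\eps))$ on $\{\zeta<0\}$. Here $b_\eta=b+O(\eta)$ is smooth and
independent of $x$ and $\eps$, $\cT b=0$, and $b\,|\zeta|\to1$ at $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
If one step changes $\zeta$ to $\zeta'$, then
\[
\Phi(\zeta'/\sqrt\eps)-\Phi(\zeta/\sqrt\eps)
=e_\eps\int_0^{(\zeta'-\zeta)/\eps}e^{-\zeta v-\eps v^2/2}\,dv .
\]
Hence $(\cP-1)\Phi(\zeta/\sqrt\eps)=e_\eps(r_0+\eps r_1+O(\eps^2))$, with $r_0,r_1:\cN\to\cB$ smooth
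also across $\{\zeta=0\}$. Away from this hypersurface,
\begin{equation}\label{eq:mills}
\Phi(\zeta/\sqrt\eps)-1_{\{\zeta>0\}}=e_\eps\big(-\zeta^{-1}+\eps\zeta^{-3}+O(\eps^2)\big).
\end{equation}
So there \eqref{eq:wkb1} gives $r_0=-(L-1)\zeta^{-1}$ and $r_1=(L-1)\zeta^{-3}-\cM\zeta^{-1}$.

On $\{\zeta=0\}$ we have $\nabla U=0$ and hence $h=1$. Therefore $u_0=(1-h)/\zeta+wh$ is smooth for
every smooth scalar function $w$. Off $\{\zeta=0\}$,
\[
r_0+(L-1)u_0=0,\qquad \ell(r_1+\cM u_0)=\cT(w-\zeta^{-1}).
\]
The first identity extends to $\cN$ by continuity. The second one, with $w=0$, shows that
$\cT\zeta^{-1}$ extends to a smooth function on $\cN$.

Let $Y_t$ be the flow of $H_p(y,-\nabla U)$. For smooth $\psi$, the function
\[
w=-\int_0^\infty\psi(Y_t)\exp\Big(\int_0^t\kappa(Y_r)\,dr\Big)dt
\]
solves $\cT w=\psi$. It is smooth, because $Y_t$ converges to a linearly stable equilibrium at which
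$\kappa<0$. Take $\psi=\cT\zeta^{-1}-\eta$. Then $\ell(r_1+\cM u_0)=-\eta$ on $\cN$, so we can solve
$(L-1)u_1=-\eta h-r_1-\cM u_0$. Put
\[
q_\eta=\Phi(\zeta/\sqrt\eps)+e_\eps(u_0+\eps u_1).
\]
Then a) is clear and b) follows from \eqref{eq:wkb1}. By \eqref{eq:mills}, c) holds with
$b_\eta=w-\zeta^{-1}$ and $b=b_0$.
\end{proof}

We next identify $K$ as a conserved quantity. Let $W$ and $W'$ be two families of symmetric matrices
whose graphs are invariant under the linearization of \eqref{eq:ham} along one orbit. Let $Y$ and
$Y'$ solve $\dot Y=(H_{py}+H_{pp}W)Y$ and $\dot Y'=(H_{py}+H_{pp}W')Y'$ with $Y(0)=Y'(0)=I$. The flow
preserves the symplectic form, so
\begin{equation}\label{eq:wronski}
Y^\top(W-W')Y'\ \text{ is constant},\qquad
\tfrac d{dt}\log(\det Y\det Y')=\tr\big(2H_{py}+H_{pp}(W+W')\big).
\end{equation}

\begin{lemma}\label{lem:current}
The limit \eqref{eq:K} exists, it is positive, and for every $t$
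\[
K=\frac{b(\gamma(t))\,\beta(t)\,|\dot\gamma(t)|}{\sqrt{\pdet(W_a(t)-W_s(t))}}\,.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:wronski} to $W_a$ and $W_s$, and pass to adjugate matrices. The adjugate of $W_a-W_s$
is $\pdet(W_a-W_s)\,\dot\gamma\dot\gamma^\top/|\dot\gamma|^2$. Both $Y$ and $Y'$ map $\dot\gamma(0)$
to $\dot\gamma(t)$. Hence $\pdet(W_a-W_s)\,|\dot\gamma|^{-2}\det Y\det Y'$ is constant, and
\[
\frac d{dt}\log\frac{|\dot\gamma|}{\sqrt{\pdet(W_a-W_s)}}
=\tr\big(H_{py}+\tfrac12H_{pp}(W_a+W_s)\big).
\]
From $\cT b=0$ and $W_s=-D^2U$ we get $\frac d{dt}\log b(\gamma)=-c-\frac12\tr(H_{pp}W_s)$. Adding
$\frac d{dt}\log\beta$ from \eqref{eq:beta} gives zero. So the right hand side in the lemma is
constant. Now let $t\to\infty$, and use $b|\zeta|\to1$ and $\zeta^2=2U=2(\Delta-V)$ on $\gamma$.
\end{proof}

The following two lemmas provide bounds on the exponential scale. They will serve to discard
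trajectories that stray from $\Gamma$. The first one is proved in the appendix.

\begin{lemma}\label{lem:ld}
The action is lower semicontinuous on sets of uniformly Lipschitz paths, and it vanishes only on
averaged orbits. Let $\cC$ be a compact set of uniformly Lipschitz paths $\phi:[0,t_\phi]\to\R^d$ of
bounded duration, and let $v<\inf_\cC\cI$. Then there is $\delta>0$ such that
\[
\PP_z\big(\exists\phi\in\cC:\ |y_j-\phi(\eps j)|<\delta\text{ for all }j\leqslant t_\phi/\eps\big)
\leqslant e^{-v/\eps}.
\]
\end{lemma}

Rescaled trajectories in $D$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem,
Lemma~\ref{lem:ld} therefore applies to any event on which a trajectory of bounded rescaled duration
satisfies closed constraints up to an error $o(1)$. From now on $N=2\lceil\eps^{-4}\rceil$.

\begin{lemma}\label{lem:rough}
Let $C\subset\overline D$ be compact, let $\psi$ be continuous near $C$, and let $V+\psi>v$ on $C$.
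Then there are $v'>v$ and a neighbourhood $C'$ of $C$ such that, for all $n\geqslant N/2$,
\[
\E_z\big[e^{-\psi(y_n)/\eps};\ y_n\in C',\ \tau>n\big]\leqslant e^{-v'/\eps}\,\PP_z(\tau>n-N/2).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: returns to the sink.} Fix a small $\delta>0$. The only complete averaged orbit in
$\overline D\setminus B(a,\delta)$ is $\{s\}$. Indeed, every forward orbit in this set tends to $s$.
So the $\alpha$-limit set of a complete orbit contains $s$. If the orbit is not $\{s\}$, then its
closure contains a branch of the unstable manifold of $s$. But one branch tends to $a$, and the other
one leaves $\overline D$.

By compactness there is $R$ such that every averaged orbit of duration $2R$ in
$\overline D\setminus B(a,\delta)$ has its midpoint in $B(s,\rho)$. Let $n_0\leqslant N$. Apply
Lemma~\ref{lem:ld} at every starting time. Outside an event of probability at most $Ne^{-v_1/\eps}$,
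where $v_1>0$, a trajectory that stays in $D\setminus B(a,\delta)$ for $n_0$ steps lies in
$B(s,\rho)$ at all but the first and last $O(1/\eps)$ of them.

By \eqref{eq:wkb2} with $A=1$, the function $\Psi=e^{-U/\eps}(h+\eps u_1)$ satisfies
$\cP\Psi\leqslant(1-\eps\lambda/2)\Psi$ on $X\times B(s,\rho)$. So the probability of staying in this
ball for $n$ steps is at most $e^{O(1/\eps)}(1-\eps\lambda/2)^n$. Hence, for a suitable
$n_0=O(\eps^{-2})$, the chain stays in $D\setminus B(a,\delta)$ for $n_0$ steps with probability at
most $1/2$. For $N/2$ steps this probability is then smaller than $e^{-M/\eps}$, for every $M$.

\emph{Step 2.} By compactness and the Markov property it suffices to prove the following. If
$y^*\in\overline D$ and $v<V(y^*)$, then there is $\delta'>0$ with
\[
\PP_z(|y_n-y^*|<\delta',\ \tau>n)\leqslant e^{-v/\eps}\qquad\text{for }n=N/2 .
\]
We may assume that $y^*\neq a$. Take $\delta$ small. By Step~1 we may assume that the trajectory
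visits $B(a,\delta)$. Consider it after its last visit. If it avoids $B(s,\delta)$, it forms one
\emph{leg}, from $B(a,\delta)$ to $B(y^*,\delta')$. Otherwise we keep two legs. The first ends at the
first visit to $B(s,\delta)$. The second runs from the last visit to $B(s,\delta)$ to
$B(y^*,\delta')$, and it is not needed if $y^*=s$.

Between its ends, a leg avoids both balls of radius $\delta$. The rest of $\overline D$ contains no
long averaged orbit, so the action of a path in it grows linearly with the duration. By
Lemma~\ref{lem:ld}, legs with more than $R'/\eps$ steps are negligible if $R'$ is large. For shorter
legs we use Lemma~\ref{lem:ld} again. By lower semicontinuity, the cost of ending in $B(y^*,\delta')$
approaches that of ending at $y^*$ as $\delta'\to0$. Since $H_{pp}>0$, straight segments inside the
two balls cost $O(\delta^2)$. As $m(a,s)+m(s,y^*)\geqslant V(y^*)$, the total cost of the legs exceeds
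$v$ if $\delta$, and then $\delta'$, is small. The Markov property and a union bound over the at most
$N^2$ starting times of the legs finish the proof.
\end{proof}

We turn to the sharp distribution of $y_N$ near the sink. Take $a=0$, and let $V^*\geqslant0$ be the
Legendre transform of $V$ near $0$.

\begin{lemma}\label{lem:laplace}
There are $v,p_0>0$ and an event $\cG\subset\{\tau>N\}$ with
$\PP_z(\{\tau>N\}\setminus\cG)\leqslant e^{-v/\eps}$ such that, uniformly in $|p|\leqslant p_0$,
\[
\E_z\big[e^{\ip p{y_N}/\eps}h_{y_N,p}(x_N);\cG\big]
=e^{V^*(p)/\eps}\big(A_\infty(p)\,\PP_z(\tau>N)+o(1)\big).
\]
The function $A_\infty$ is continuous, and
$A_\infty(\varpi(t))\sqrt{\det D^2V(\gamma(t))}=\beta(t)$ for all sufficiently negative $t$.
\end{lemma}

\begin{proof}
\emph{Step 1: the phase.} We solve $\partial_tS+H(y,\nabla S)=0$ for $t\leqslant0$, with
$S(0,y)=\ip py$. The characteristic through $(-R,y)$ is the solution $(Y,P)$ of \eqref{eq:ham} with
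$Y(-R)=y$ and $P(0)=p$. The linear part of this problem is
\[
\dot Y=JY+Q(a)P,\qquad \dot P=-J^\top P,\qquad J=D\bar\omega(a).
\]
As $J$ is stable, its solution operator is bounded in the supremum norm, uniformly in $R$. By the
contraction principle there is a unique small solution for $(y,p)$ in a fixed neighbourhood of $0$.
Its derivatives in $(y,p)$ are bounded uniformly in $R$.

Since $H(y,0)=0$, the second equation in \eqref{eq:ham} has the form $\dot P=-\tilde J(Y,P)P$, with
$\tilde J$ smooth and close to $J^\top$. So $\nabla S(-R,y)=P(-R)$ and each of its derivatives in $y$
is $O(|p|e^{-\mu R})$, for some $\mu>0$. By the equation for $S$ the same holds for derivatives in
$t$, and $S=O(|p|)$. Choose a small ball $B$ around $0$, in a Euclidean norm adapted to $J$, and then
$p_0$. We can arrange that the field $H_p(y,\nabla S)$ maps $2B$ into itself and contracts it
uniformly.

Let $(Y^*,P^*)$ be the orbit in the local unstable manifold with $P^*(0)=p$. It is a characteristic
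of $S$ on which $H=0$. Hence $S(t,Y^*(t))-V(Y^*(t))=V^*(p)$ for all $t\leqslant0$. It follows that
$S(-R,y)=V^*(p)+O(e^{-\mu R})$ on $2B$, after decreasing $\mu$ if necessary.

\emph{Step 2: the amplitude.} Regard $t$ as one more slow variable, with speed $1$. This adds the
momentum of $t$ to $H$ and changes none of $h$, $\ell$, $c$. So Lemma~\ref{lem:wkb} applies to
$S(t,y)$, with $\kappa=\frac12\tr(H_{pp}D_y^2S)+c$. This function and its derivatives are
$O(e^{\mu t})$, because $c(y,0)=0$. The solution of $\cT A=0$ with $A(0,\cdot)=1$ is
\[
A(-R,y)=\exp\int_{-R}^0\kappa(t,Y(t))\,dt .
\]
It is bounded with all its derivatives. As $R\to\infty$ it converges uniformly on $2B$ to
$A_\infty(p)=\exp\int_{-\infty}^0\kappa(t,Y^*(t))\,dt$.

Apply \eqref{eq:wronski} along $(Y^*,P^*)$ to $W=D^2V$ and $W'=D_y^2S$. Here $W'$ vanishes at $t=0$
and at $t=-\infty$. We obtain
\[
\det D^2V(Y^*(0))=\det D^2V(a)\,\exp\Big(-\int_{-\infty}^0\tr\big(2H_{py}+H_{pp}(W+W')\big)\Big).
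\]
Multiplying the square root by $A_\infty(p)$ cancels $W'$ and gives \eqref{eq:beta}.

\emph{Step 3.} Let $n_1=N-\lceil\eps^{-3/2}\rceil$. Let $\cG$ be the event that $\tau>N$ and
$y_j\in B$ for $n_1\leqslant j\leqslant N$. Lemma~\ref{lem:rough} with $C=\overline D\setminus B$
gives $v>0$ such that $\PP_z(\{\tau>n_1\}\setminus\cG)\leqslant e^{-v/\eps}$. Let $\Psi_j$ be the
function $e^{S/\eps}(Ah+\eps u_1)$ from \eqref{eq:wkb2}, evaluated at time $\eps(j-N)$ and at $z_j$.
As long as $y_j\in B$, one step multiplies its conditional expectation by $1+O(\eps^2)$. The product
of these $N-n_1$ factors tends to $1$. Trajectories that leave $B$ contribute at most
$e^{(O(p_0)-v)/\eps}$, which tends to $0$ if $p_0$ is small. Finally, by Steps~1 and~2,
\[
\Psi_{n_1}=e^{V^*(p)/\eps}\big(A_\infty(p)+o(1)\big),\qquad
\Psi_N=e^{\ip p{y_N}/\eps}\big(h_{y_N,p}(x_N)+O(\eps)\big).\qedhere
\]
\end{proof}

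\begin{lemma}\label{lem:occupation}
Every compact arc $\Gamma_0\subset\gamma(\R)$ sufficiently close to $a$ has a neighbourhood in
$\cN\cap\Omega$ with the following property. For each continuous $u$ with compact support in it,
\[
\E_z\big[(e_\eps\,h\,u)(z_N);\tau>N\big]
=\frac{e^{-\Delta/\eps}}{2\pi}
\Big(\PP_z(\tau>N)\int\frac{u(\gamma)\,\beta\,|\dot\gamma|}{\sqrt{\pdet(W_a-W_s)}}\,dt+o(1)\Big).
\]
\end{lemma}

\begin{proof}
On $\gamma$ we have $U+V=\Delta$ and $\nabla V=\varpi=-\nabla U$, and $D^2(U+V)=W_a-W_s$. By
Lemma~\ref{lem:geometry}(ii) we can choose the neighbourhood so that $U+V-\Delta$ is comparable to
the squared distance from $\gamma$ on it. We also require $V<v/2$ and $|\nabla V|<p_0/2$ there. Then
the complement of $\cG$ contributes $O(e^{-(\Delta+v/2)/\eps})$ and can be ignored.

Let $y^*$ lie in the neighbourhood and put $p=\nabla V(y^*)$. Consider the law of
$(y_N-y^*)/\sqrt\eps$ with the weight
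$1_\cG\,h_{y_N,p}(x_N)\,e^{(\ip p{y_N}-V^*(p))/\eps}$. Apply Lemma~\ref{lem:laplace} at
$p+\sqrt\eps\,\xi$. It shows that the Laplace transform of this measure at $\xi$ is
\[
\PP_z(\tau>N)\,A_\infty(p)\exp\big(\tfrac12\ip\xi{D^2V(y^*)^{-1}\xi}\big)+o(1).
\]
Along any sequence on which $y^*$ and $\PP_z(\tau>N)$ converge, the measures therefore converge
weakly to a multiple of a Gaussian. Define a measure $M_\eps$ by
\[
M_\eps(\,\cdot\,)=(2\pi\eps)^{d/2}\,
\E_z\big[e^{V(y_N)/\eps}h_{y_N,\nabla V(y_N)}(x_N);\ y_N\in\,\cdot\,,\ \cG\big].
\]
By Taylor's formula for $V$, the factor $e^{V/\eps}$ cancels the Gaussian density. So for fixed
$\vartheta>0$, the cube $\square$ with centre $y^*$ and side $\vartheta\sqrt\eps$ satisfies
\begin{equation}\label{eq:cubes}
M_\eps(\square)=\Big(\PP_z(\tau>N)\,A_\infty(p)\sqrt{\det D^2V(y^*)}+o(1)\Big)\,|\square| ,
\end{equation}
uniformly in $y^*$ and $z$.

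The expectation we want, restricted to $\cG$, is the integral of
$\sqrt{\eps/2\pi}\,(2\pi\eps)^{-d/2}e^{-(U+V)/\eps}u$ against $M_\eps$, up to a factor
$h_{y,-\nabla U}/h_{y,\nabla V}$. This factor is bounded and tends to $1$ as $y$ approaches $\gamma$.
Cover the support of $u$ by cubes as above. By \eqref{eq:cubes} and the Gaussian decay of
$e^{-(U+V-\Delta)/\eps}$, the cubes at distance more than $R\sqrt\eps$ from $\gamma$ contribute
arbitrarily little if $R$ is large. On each of the other cubes this function varies by a factor
$1+O(R\vartheta)$. Let $\eps\to0$, then $\vartheta\to0$, then $R\to\infty$. This allows us to replace
$M_\eps$ by the density in \eqref{eq:cubes}, which equals $\PP_z(\tau>N)\beta$ on $\gamma$. Laplace's
method in the $d-1$ directions normal to $\gamma$ gives the factor
$(2\pi\eps)^{(d-1)/2}\pdet(W_a-W_s)^{-1/2}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
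\emph{Step 1: the test function.} Choose an arc $\Gamma_0=\gamma([t_1,t_2])$ as in
Lemma~\ref{lem:occupation}. Let $\chi:\R^d\to[0,1]$ be smooth with compact support in $\cN$, equal to
$0$ near $\gamma((-\infty,t_1])\cup\{a\}$, and equal to $1$ near
$\gamma([t_2,\infty))\cup\overline{B(s,\rho)}$. Let $\chi_0:\R^d\to[0,1]$ be smooth, equal to $1$ near
$\Gamma_0$, and supported in the neighbourhood from that lemma. For small $\eta\ne0$ put
\[
G_\eta=\chi\,q_\eta+\eps\,e_\eps\,\chi_0\,b_\eta\ip{\nabla\chi}{\partial_ph},
\]
extended by zero. Then $-o(1)\leqslant G_\eta\leqslant1+o(1)$. On $X\times D$ write
\[
(\cP-1)G_\eta=\chi\,(\cP-1)q_\eta+r_\eta .
\]
By Lemma~\ref{lem:committor}b), the first term has the sign of $-\eta$. The remainder $r_\eta$
vanishes outside an $O(\eps)$-neighbourhood of $\supp\nabla\chi$. Where $\chi_0=1$, we compute it from
Lemma~\ref{lem:committor}c) and \eqref{eq:wkb1}:
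\[
r_\eta=\eps\,e_\eps\Big(b_\eta\ip{\nabla\chi}{L(\omega h)+(L-1)\partial_ph}+O(\eps)\Big).
\]
Together with \eqref{eq:dh} this gives, on all of $X\times D$,
\[
r_\eta=\eps\,e_\eps\,\chi_0\,h\,\big(b_\eta\ip{H_p}{\nabla\chi}+O(\eps)\big)+\mathcal E ,
\]
where $\mathcal E$ vanishes outside an $o(1)$-neighbourhood of the compact set
\[
C=\overline D\cap\supp\nabla\chi\cap\overline{\{\chi_0<1\}}\subset\overline\Omega\setminus\Gamma .
\]
Near $C$, the points of $D$ lie in $\Omega$, where $\zeta<0$. So $\mathcal E=O(e^{-U/\eps})$ by
Lemma~\ref{lem:committor}a). On $C$ we have $V+U\geqslant V+m(\cdot,s)>\Delta$. By
Lemma~\ref{lem:rough}, the contribution of $\mathcal E$ at time $N$ is therefore $o(k_\eps)$.

To the main term we apply Lemmas~\ref{lem:occupation} and~\ref{lem:current}. Note that
$\int\ip{H_p}{\nabla\chi}\,dt=\int\frac d{dt}\chi(\gamma(t))\,dt=1$. Using the Markov property at time
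$n-N$, we obtain for all $n\geqslant N$
\begin{equation}\label{eq:flux}
\E_z[r_\eta(z_n);\tau>n]
=k_\eps\Big((1+O(\eta))\,\PP_z(\tau>n)+o(1)\,\PP_z(\tau>n-N)\Big).
\end{equation}

\emph{Step 2: the mean.} For $n'>N$,
\begin{equation}\label{eq:dynkin}
\E_zG_\eta(z_{n'\wedge\tau})-\E_zG_\eta(z_{N\wedge\tau})
=\sum_{N\leqslant n<n'}\E_z\big[(\cP-1)G_\eta(z_n);\tau>n\big].
\end{equation}
Take $\eta<0$. The left hand side is at most $1+o(1)$. By \eqref{eq:flux} and $k_\eps N\to0$, the
right hand side is at least $(1-O(|\eta|)-o(1))\,k_\eps\E_z(\tau\wedge n')-o(1)$. Letting
$n'\to\infty$, $\eps\to0$ and $\eta\to0$ in this order gives
\begin{equation}\label{eq:upper}
\sup_{z\in X\times D}k_\eps\E_z\tau\leqslant1+o(1).
\end{equation}

Now let $\eta>0$ and $z\in X\times\Omega_0$. We may assume that $\Omega_0$ contains a small
neighbourhood of $a$. By Lemma~\ref{lem:ld} there is $R$ such that, with exponentially small
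probability of failure, the chain stays in $\Omega$ for $R/\eps$ steps and is then back in $\Omega_0$.
Iterating this gives $\PP_z(\tau\leqslant N)\to0$. By Lemma~\ref{lem:rough}, $y_N$ is close to $a$
with probability tending to $1$. Hence $\E_zG_\eta(z_{N\wedge\tau})\to0$.

On the compact set $\partial D\cap\partial\Omega$ we have $V>\Delta$. By Lemma~\ref{lem:rough} it has
a neighbourhood that is visited at some time $n\in[N,\tau)$ with probability at most
$e^{-v'/\eps}\E_z\tau$, where $v'>\Delta$. This tends to $0$ by \eqref{eq:upper}. Outside that
neighbourhood, $\partial D$ lies on the sphere around $s$ and away from $\overline\Omega$. There
$\chi=1$ and $\zeta$ is bounded below by a positive constant. Thus $\E_zG_\eta(z_\tau)\to1$. Now
\eqref{eq:dynkin} with $n'\to\infty$ and \eqref{eq:flux} give
\[
1-o(1)\leqslant(1+O(\eta)+o(1))\,k_\eps\E_z\tau .
\]
Since $\eta$ is arbitrary, $k_\eps\E_z\tau\to1$.

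\emph{Step 3: the distribution.} Let $t>0$ and $n=\lfloor t/k_\eps\rfloor$. By Lemma~\ref{lem:rough},
$\PP_z(\tau>n,\ y_n\notin\Omega_0)\to0$. Step~2 and the Markov property then give
$k_\eps\E_z(\tau-n)^+=\PP_z(\tau>n)+o(1)$. So the function
$w_\eps(t)=\int_t^\infty\PP_z(k_\eps\tau>r)\,dr$ satisfies $w_\eps(0)\to1$, and
$w_\eps'+w_\eps\to0$ boundedly for almost every $t$. Hence $w_\eps(t)\to e^{-t}$, and
$\PP_z(k_\eps\tau>t)=w_\eps(t)+o(1)\to e^{-t}$.
\end{proof}

Every estimate in this proof tolerates displacements of order $\eps$. So the theorem and
\eqref{eq:upper} also hold, with the same $k_\eps$, if $D$ is replaced by its inner or outer parallel
set at a distance $O(\eps)$. By the Markov property, \eqref{eq:upper} also gives exponential tail
bounds for $k_\eps\tau$ that are uniform in $z$ and $\eps$.

\begin{proof}[Proof of the Corollary]
For $y\in[a,s]$ the function $H(y,\cdot)$ is strictly convex, and it tends to $\infty$ as
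$p\to\infty$ by the variational principle. So $p(y)$ is the unique zero of the strictly increasing
smooth function $H(y,p)/p$. It is smooth on $[a,s]$, vanishes at $a$ and $s$, and is positive in
between, where also $H_p(y,p(y))>0$. Its graph is therefore a heteroclinic orbit. We have
$\cL(y,v)\geqslant p(y)v$, with equality along this orbit. Hence $\Delta=\int_a^sp$.

Part b) of Hypothesis~\ref{hyp:instanton} holds, because every path from $y<a$ to $s$ passes through
$a$. Part c) holds because $\cW^u$ is a curve. Moreover $W_a=p'$, $\pdet=1$, $dt=dy/H_p$,
$p'(a)=2|\bar\omega'(a)|/Q(a)$, and $|\dot\gamma|/|\zeta|\to\sqrt{\lambda Q(s)/2}$ as $t\to\infty$.
Inserting this in \eqref{eq:K} gives \eqref{eq:K1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:anosov}]
By means of a Markov partition we may assume that $T$ is a shift \cite{Bowen}. By Sinai's lemma
\cite[Chapter~1]{PPol} there is a bounded linear map $\varphi\mapsto u$, into H\"older functions of a
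smaller exponent, such that $\varphi+u\circ T-u$ depends only on $(\theta_j)_{j\leqslant0}$. Apply it
to the term of order $\eps$ and substitute $y+\eps u(\theta,y)$ for $y$. Then do the same at order
$\eps^2$. In the new coordinates
\[
f_\theta(y)=y+\eps\,\omega(\theta,y)+\eps^2\omega_1(\theta,y)+\eps^3r(\theta,y,\eps).
\]
Here $\omega$ and $\omega_1$ depend only on $(\theta_j)_{j\leqslant0}$, and $\omega$ is cohomologous
to $\tilde\omega(\cdot,y,0)$. The remainder $r$ is uniformly H\"older in $\theta$ with values in
$C^2$.

If $\theta$ and $\theta'$ agree at all negative coordinates, put
\[
\Pi_{\theta,\theta'}=\lim_{n\to\infty}f^n_{T^{-n}\theta'}\circ\big(f^n_{T^{-n}\theta}\big)^{-1}.
\]
Consecutive terms differ in $C^1$ by $O\big(\eps^3\vartheta^n(1+O(\eps))^{n}\big)$, with
$\vartheta<1$. So the limit exists and equals $\mathrm{id}+O(\eps^3)$ in $C^1$. These maps satisfy
$\Pi_{\theta',\theta''}\circ\Pi_{\theta,\theta'}=\Pi_{\theta,\theta''}$. If also
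$\theta_0=\theta_0'$, then
$\Pi_{T\theta,T\theta'}\circ f_\theta=f_{\theta'}\circ\Pi_{\theta,\theta'}$.

Let $\theta^*$ agree with $\theta$ at the coordinates $j\leqslant0$, and have a future that depends
only on $\theta_0$. Put $\tilde y_n=\Pi_{T^n\theta,(T^n\theta)^*}(y_n)$. Then
\[
\tilde y_1=\Pi_{T(\theta^*),(T\theta)^*}\circ f_{\theta^*}(\tilde y_0)
=\tilde y_0+\eps\,\omega(\theta,\tilde y_0)+\eps^2\omega_1(\theta,\tilde y_0)+O(\eps^3),
\]
and this depends on $\theta$ only through $(\theta_j)_{j\leqslant1}$. Under $\nu$, the pasts
$x_n=(\theta_j)_{j\leqslant n}$ form a Markov chain with H\"older weights $e^g$, where $g$ is
cohomologous to $\psi$. So if $(\theta,\tilde y_0)$ has a product law, then $(x_n,\tilde y_n)$
satisfies Hypothesis~\ref{hyp:chain}, with the given function $H$.

The total change of coordinates is $\mathrm{id}+O(\eps)$ in $C^1$ on each fibre. So the actual law of
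$(\theta,\tilde y_0)$ has a uniformly bounded density with respect to $\nu\times dy$. This density
tends to $\varrho$ in $L^2$. Also, $\tau$ lies between the exit times of $\tilde y_n$ from an inner
and an outer parallel set of $D$. Theorem~\ref{theo:main} and the uniform tail bounds now give both
claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sigmoid}]
a) We treat $\tau_+$. The reflection $y\mapsto-y$ reduces $\tau_-$ to the same computation, with
$\cos$ replaced by $-\cos$. We have $H(y,p)=pF(y)+\Lambda(\alpha p)$. Take $\Omega=(-R,0)$, with $R$
so large that $F(-R)>\alpha$. Then $V(-R)=\infty$, and the chain cannot exit at $-R$. We have
$\max_{[0,\sqrt3]}F=2/3$. The function $\cos2\pi x$ has mean $1$ on the fixed point $0$ and mean
$-1/2$ on the orbit $\{1/3,2/3\}$. So the Corollary applies to $\tau_+$ if $\alpha>2/3$, and to
$\tau_-$ if $\alpha>4/3$.

The square root in \eqref{eq:K1} equals $\sqrt2$. The functions $h$, $\ell$ and $H_{pp}$ depend only
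on $p$. On the heteroclinic orbit $F=-\Lambda(\alpha p)/p$. So there $H_p$ is also a function of $p$
alone, and $dF=-H_p\,dp/p$. Using $dp=-H_y\,dt$ we find
\[
\big(c-H_{py}-\tfrac12H_{pp}p'\big)\,dt
=p\,\omega_1\,dt+\Big(\ell(\partial_ph)+\tfrac12H_p+\frac1p-\frac{H_{pp}}{2H_p}\Big)dp .
\]
The last bracket is a function of $p$ that is continuous at $0$. As $p$ starts and ends at $0$, its
integral vanishes. What remains is $K_+$.

b) All Fourier coefficients of $\sum_{j<n}\cos(2\pi2^jx)$ are nonnegative, and hence so are its
moments. Therefore $\Lambda(u)\geqslant\Lambda(-u)$ for $u\geqslant0$. Both sides are real analytic.
As $u\to\infty$, $\Lambda(u)/u\to1$, while $\Lambda(-u)/u$ has a smaller limit, since no invariant
measure is concentrated at $x=1/2$. So the inequality is strict outside a discrete set. It follows
that $p_+<p_-$ almost everywhere, and $\Delta_+<\Delta_-$.

Write $k_\pm$ for the two rates, so that $k_-/k_+\to0$. Split a trajectory into alternating phases.
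A lower phase starts when $y\leqslant-\rho$ and lasts until $y\geqslant\rho$. An upper phase then
lasts until $y\leqslant-\rho$. Given the past, the lengths of all phases after the first have mean
$(1+o(1))/k_+$ and $(1+o(1))/k_-$ respectively, and bounded variance for fixed $\eps$. By
Lemma~\ref{lem:rough}, the mean number of steps with $y>-\rho$ in a lower phase is $o(1/k_+)$. By the
law of large numbers for martingales, the upper and lower frequencies of $\{y_n\leqslant-\rho\}$ are
therefore almost surely $(1+o(1))\,k_-/k_+$.

The graph $\varphi$ is a pullback limit, so it depends only on $x$. Hence
$\varphi(T^n\theta)/\sqrt\eps$ is a trajectory of the chain. Birkhoff's theorem identifies the
frequency with the measure in the statement.
\end{proof}

\appendix
\section{Further proofs}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
At an equilibrium of the averaged equation with Jacobian matrix $J$, the linearization of
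\eqref{eq:ham} is $\dot y=Jy+Qp$, $\dot p=-J^\top p$. The manifolds $\cW^u$ and $\cW^s$ are smooth,
Lagrangian, and contained in $\{H=0\}$.

(i) The matrix $\Sigma=\int_0^\infty e^{tJ}Qe^{tJ^\top}dt$ is positive definite and solves
$J\Sigma+\Sigma J^\top+Q=0$. So the subspace $p=\Sigma^{-1}y$ is invariant. On it $\dot p=-J^\top p$,
so it is the unstable subspace. The local unstable manifold is thus the graph of some $\nabla V_0$,
with $V_0(a)=0$ and $D^2V_0(a)=\Sigma^{-1}$. We have $\cL(y,v)\geqslant\ip{\nabla V_0}v$, with
equality along the projections of orbits in this manifold. Since $a$ is a strict local minimum of
$V_0$, it follows that $V=V_0$ near $a$, and that $V$ has a positive lower bound elsewhere.

(ii) The zero section is invariant, and no orbit in it leaves $a$. So $\varpi\ne0$. By strict
convexity, $\cL(\gamma,\dot\gamma)=\ip\varpi{\dot\gamma}>0$ while $\gamma$ is in or near
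$\overline\Omega$. Short straight segments near $a$ and $s$ have small action. As
$\cI(\gamma)=V(s)$, every piece of $\gamma$ therefore minimizes the action between its ends, and
$V(\gamma(t))=\cI(\gamma|_{(-\infty,t]})<\Delta$. Hence $\gamma$ does not meet $\partial\Omega$, does
not return to $a$, has no loops, and has $\dot\gamma\neq0$.

By minimality, the second variation of $\cI$ at $\gamma$ is nonnegative on piecewise smooth fields
that decay exponentially at both ends. Suppose that $\cW^s$ had a nonzero vertical tangent vector at
time $t_0$. This gives a decaying Jacobi field on $[t_0,\infty)$ that vanishes at $t_0$. Its
derivative at $t_0$ is nonzero, because $H_{pp}>0$. Extended by zero, it has second variation $0$ and
is thus a minimizer. But minimizers have no corners. The same argument applies to $\cW^u$. So $W_a$
and $W_s$ exist.

Given $\xi\in\R^d$, take the Jacobi fields with value $\xi$ at time $t$ that are tangent to $\cW^u$
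before $t$ and to $\cW^s$ after $t$. The resulting broken field has second variation
$\ip\xi{(W_a-W_s)\xi}$, which is therefore nonnegative. Moreover $(W_a-W_s)\xi=0$ exactly when the
two pieces form a bounded solution of the linearized system. Now use
Hypothesis~\ref{hyp:instanton}c).

(iii) At $s$, choose a vector $e$ with $J^\top e=\lambda e$ and $\ip e{Qe}=2\lambda$. The subspace
$p=-\ip ey\,e$ is invariant. On it, $\ip ey$ decays at rate $\lambda$, and on $e^\perp$ the dynamics
is the stable part of $J$. So it is the stable subspace. Locally $\cW^s$ is thus the graph of some
$-\nabla U$, with $U(s)=0$ and $D^2U(s)=ee^\top$. This graph contains the local stable manifold of the
averaged flow, as a subset of the zero section. So $U$ and $\nabla U$ vanish on that hypersurface, and
$U=\zeta^2/2$ for a smooth defining function $\zeta$ of it. We choose the sign so that $\zeta<0$ in
$\Omega$.

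By (ii), the projection of $\cW^s$ to $\R^d$ is injective on the heteroclinic orbit and a local
diffeomorphism along it. So $U$ extends to a thin neighbourhood of $\gamma(\R)$ inside $\Omega$. It is
positive there, and we extend $\zeta$ as $-\sqrt{2U}$. Let $\cN$ be the set of points of this domain
whose orbits under $H_p(y,-\nabla U)$ stay in it and converge to $s$. It is open and contains
$\Gamma\setminus\{a\}$. Along these orbits $\cL=-\frac d{dt}U$, so $m(\cdot,s)\leqslant U$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ld}]
By measurable selection and approximation,
\[
\cI(\phi)=\sup_{p(\cdot)}\int\big(\ip{p(t)}{\dot\phi(t)}-H(\phi(t),p(t))\big)\,dt ,
\]
where the supremum is over smooth functions $p(\cdot)$. Integration by parts shows that each of these
integrals is continuous in $\phi$. So $\cI$ is lower semicontinuous. Since $H$ is differentiable at
$p=0$, we have $\cL(y,v)=0$ only for $v=\bar\omega(y)$.

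Fix $\phi\in\cC$, and choose $p(\cdot)$ for which the integral exceeds $v$. With $p_j=p(\eps j)$, put
\[
Z_n=h_{y_n,p_n}(x_n)\,
\exp\sum_{j<n}\Big(\eps^{-1}\ip{p_j}{y_{j+1}-y_j}-H(y_j,p_j)\Big).
\]
As long as $y_n$ stays in a fixed bounded set, the identity $Lh=e^Hh$ gives
$\E[Z_{n+1}\mid z_0,\dots,z_n]\leqslant(1+O(\eps))Z_n$. So the process stopped on leaving that set
has bounded expectation for $n=O(1/\eps)$. Suppose that the trajectory is $\delta$-close to $\phi$ up
to the step $n=\lfloor(t_\phi-\delta)/\eps\rfloor$. Summation by parts then gives
$Z_n\geqslant e^{v'/\eps}$ for some $v'>v$, provided $\delta$ is small. By Markov's inequality this
event has probability $O(e^{-v'/\eps})$. Finitely many events of this kind cover the event in the
lemma, because $\cC$ is compact.
\end{proof}

\end{document}
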